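\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\title[Martin boundary of $\F_r\times\Z^d$ and of $B_3$]{Martin boundary of a random walk on $\F_r\times\Z^d$ and on the braid group $B_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Martin boundary, random walk, free group, braid group, ratio limit theorem}
\subjclass{Primary 60J50; Secondary 60B15, 60F10, 31C35}

\begin{document}

\begin{abstract}
We determine the Martin compactification of every irreducible, finitely supported random walk on a group containing $\F_r\times\Z^d$, $r\ge2$, with finite index. The braid group $B_3$ is an example. No product structure or symmetry of the walk is assumed. The minimal boundary is the product of the Cantor set $\partial\F_r$ with a strictly convex body $D\subset\R^d$. The full boundary is larger: it also has a family of non-minimal points lying over $\partial D$. When $\F_r$ is replaced by any non-elementary hyperbolic group, we prove convergence of the Martin kernel in all directions that correspond to the interior of $D$. The proofs combine logarithmic asymptotics and a ratio limit theorem with a uniqueness theorem for invariant harmonic kernels at the spectral radius. They use no local limit theorem.
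\end{abstract}

\maketitle

\section{Introduction and main results}\label{s1}

Consider an irreducible transient Markov chain on a countable set, with Green function $G$ and reference point $z_0$. Its Martin boundary is the set of pointwise limits of the functions
\[
K(\cdot,z)=G(\cdot,z)/G(z_0,z)
\]
as $z$ leaves every finite set. This set contains all normalized minimal harmonic functions, and each non-negative harmonic function is a unique mixture of those (see Woess~\cite{W}). Determining the Martin compactification means more than listing the minimal functions. One has to decide along which sequences $K(\cdot,z)$ converges, and to find the non-minimal limits as well.

For finitely supported random walks on groups, two cases are classical. On $\Z^d$ the boundary of a walk with drift is a sphere, by Ney and Spitzer~\cite{NS}; see \cite{Ba,Du} for finite extensions. On a free group it is the space of ends, by Derriennic~\cite{De}, and on a non-elementary hyperbolic group it is the Gromov boundary, by Ancona~\cite{An}. The two pictures have been combined for groups that are hyperbolic relative to virtually abelian subgroups~\cite{Du,DGGP}.

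Direct products are much less understood, and the existing results concern walks that are assembled from walks on the factors. Picardello and Woess described the minimal harmonic functions of such Cartesian products~\cite{PW1}, and the full boundary for simple random walk on the product of two homogeneous trees~\cite{PW2}. For the product of a tree with $\Z$, see \cite[\S28]{W}. As an illustration, take the walk on $\F_r\times\Z$ that tosses a fair coin and then makes a simple random walk step in one of the two factors. Put $q=2r-1$. The limits of the Martin kernel have the form $e^{av}u(x)$, where $a$ belongs to the interval $D=\{a:\cosh a\le 2-2\sqrt q/(q+1)\}$. They are of two kinds.
\begin{itemize}
\item[--] If the first coordinate tends to an end of the tree, $u$ is a Poisson kernel, and the limit is minimal.
\item[--] If the first coordinate stays at a vertex $y$, then $a$ is an endpoint of $D$, and $u(x)$ is proportional to $(1+\frac{q-1}{q+1}n)q^{-n/2}$ with $n=\dist(x,y)$. This limit is not minimal.
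\end{itemize}
Such results are obtained by writing the Green function in terms of the transition probabilities of the factors and inserting sharp uniform estimates for these. There is no such formula for a general measure on $\F_r\times\Z^d$. Nor is there one on a group which is only virtually a product, such as $B_3$, where the Martin boundary was computed for the quotient by the centre~\cite{MM}. To our knowledge the Martin compactification was unknown in both situations.

In this paper we determine it for all irreducible finitely supported walks on all such groups.

\subsection{Main results}
Let $\Gamma$ be a non-elementary hyperbolic group with a word metric and Gromov boundary $\partial\Gamma$. If $\Gamma$ is free, we use a free basis. Let $I$ be a finite set, $V=\Gamma\times I$ and $d\geq1$. We identify $\Gamma$ with $\Gamma\times\{i_0\}$ for a fixed $i_0\in I$, and write $o$ for the identity. For $x,y\in V$, $\dist(x,y)$ is the distance between their $\Gamma$-components, and $|x|=\dist(o,x)$. On $\R^d$, $|\cdot|$ is the $\ell^1$-norm.

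We study a Markov chain on $E=V\times\Z^d$ which jumps from $(x,k)$ to $(y,l)$ with probability $p(x,y;l-k)$. Throughout the paper we assume the following.
\begin{enumerate}
\item[(H1)] \emph{$p(\gamma x,\gamma y;k)=p(x,y;k)$ for all $\gamma\in\Gamma$.}
\item[(H2)] \emph{For each $x$ there are finitely many $(y,k)$ with $p(x,y;k)>0$.}
\item[(H3)] \emph{The chain is irreducible on $E$.}
\end{enumerate}
If a group contains $\Gamma\times\Z^d$ with finite index, every irreducible finitely supported random walk on it is of this form, with $I$ the set of right cosets. Examples with $\Gamma$ free and $d=1$ are $B_3$, whose pure braid subgroup is $\F_2\times\Z$, and the groups of non-trivial torus knots. So are the fundamental groups of compact Seifert manifolds with non-empty boundary and hyperbolic base.

Let $G(x,y;k)$ be the mean number of visits to $(y,k)$ starting from $(x,0)$. The Martin kernel is
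\[
K\bigl((x,v),(y,k)\bigr)=G(x,y;k-v)/G(o,y;k).
\]
For $a\in\R^d$, define the twisted kernel on $V$ and its Green function by
\[
P_a(x,y)=\sum_k p(x,y;k)e^{a\cdot k},\qquad G_a(x,y)=\sum_{n\ge0}P_a^n(x,y)=\sum_kG(x,y;k)e^{a\cdot k},
\]
and put
\[
\rho(a)=\limsup_{n\to\infty}P_a^n(o,o)^{1/n},\qquad D=\{a\in\R^d:\rho(a)\le1\}.
\]
We shall see that $D$ is compact and strictly convex, that $0\in\inte D$, and that $G_a$ is finite for $a\in D$. For $(y,k)\in E$, the function
\begin{equation}\label{saddle}
a\longmapsto\log G_a(o,y)-a\cdot k
\end{equation}
is lower semicontinuous and strictly convex on $D$. We denote by $a(y,k)$ the point where it is minimal, and by $\Lambda(y,k)$ its minimum. This point plays the role of the direction of $(y,k)$. When it lies in $\inte D$, it solves $\nabla_a\log G_a(o,y)=k$.

For $\xi\in\partial\Gamma$ let
\[
K_a(x,\xi)=\lim_{z\to\xi}\frac{G_a(x,z)}{G_a(o,z)},\qquad \check K_a(y,\xi)=\lim_{z\to\xi}\frac{G_a(z,y)}{G_a(z,o)}.
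\]
These limits exist for $a\in\inte D$, and for all $a\in D$ if $\Gamma$ is free. If $\Gamma$ is free and $a\in\partial D$, there is moreover a unique positive function $H_a$ on $V\times V$ such that
\begin{equation}\label{defH}
H_a(\gamma x,\gamma y)=H_a(x,y),\qquad P_aH_a=H_a=H_aP_a,\qquad H_a(o,o)=1
\end{equation}
(see Proposition~\ref{pH} and Corollary~\ref{cvert}). We set
\[
h_{\xi,a}(x,v)=e^{a\cdot v}K_a(x,\xi),\qquad h_{y,a}(x,v)=e^{a\cdot v}H_a(x,y)/H_a(o,y).
\]

\begin{theorem}\label{th1}
Suppose that $\Gamma$ is free of rank $r\ge2$. Let $(y_n,k_n)$ tend to infinity in $E$, with $a(y_n,k_n)\to a$.
\begin{itemize}
\item[(i)] If $y_n\to\xi\in\partial\Gamma$, then $K(\cdot,(y_n,k_n))\to h_{\xi,a}$.
\item[(ii)] If $y_n=y$ for all $n$, then $a\in\partial D$ and $K(\cdot,(y_n,k_n))\to h_{y,a}$.
\item[(iii)] The map $(\zeta,a)\mapsto h_{\zeta,a}$ is a continuous surjection from the compact set
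\[
\mathcal M=(\partial\Gamma\times D)\cup(V\times\partial D)\subset(V\cup\partial\Gamma)\times D
\]
onto the Martin boundary. The functions $h_{\xi,a}$, $(\xi,a)\in\partial\Gamma\times D$, are pairwise distinct, and they form the minimal boundary. The functions $h_{y,a}$, $(y,a)\in V\times\partial D$, are not minimal. One has $h_{y,a}=h_{y',a'}$ if and only if $a=a'$ and $\check K_a(y,\cdot)/\check K_a(y',\cdot)$ is constant on $\partial\Gamma$. In that case $\dist(y,y')$ is bounded by a constant depending only on the chain.
\end{itemize}
\end{theorem}

Thus a sequence converges to a point of the Martin boundary exactly when all the limit points of $(y_n,a(y_n,k_n))$ lie in one fibre of the map in (iii). When $d=1$, the set $\partial D$ consists of two points, and we obtain the following picture.

\begin{cor}
For every irreducible finitely supported random walk on $B_3$, the minimal Martin boundary is homeomorphic to $\mathcal C\times[0,1]$, where $\mathcal C$ is the Cantor set. The rest of the Martin boundary is a countably infinite set of isolated points, whose set of accumulation points is $\mathcal C\times\{0,1\}$.
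\end{cor}

Over the interior of $D$ we do not need $\Gamma$ to be free.

\begin{theorem}\label{th2}
Let $\Gamma$ be any non-elementary hyperbolic group. If $y_n\to\xi\in\partial\Gamma$ and $a(y_n,k_n)\to a\in\inte D$, then $K(\cdot,(y_n,k_n))\to h_{\xi,a}$. Every pair $(\xi,a)\in\partial\Gamma\times\inte D$ arises in this way, and $h_{\xi,a}$ is minimal.
\end{theorem}

The limits over $\partial D$ for hyperbolic groups that are not virtually free, for instance surface groups, are not determined here.

\subsection{Overview of the proof}
That minimal harmonic functions are exponential in the $\Z^d$-variable is a classical fact~\cite{DSW}. Together with \cite{De,An}, it predicts the functions $h_{\xi,a}$. The substance of the theorems is the convergence and the description of the remaining limits.

We first show that $\log G(o,y;k)=\Lambda(y,k)+o(|y|+|k|)$. A Bernoulli part decomposition turns this rough estimate into a ratio limit theorem: every limit of the Martin kernel has the form $e^{a\cdot v}u(x)$, with $P_au=u$. The use of Bernoulli parts for this purpose is due to Foley and McDonald~\cite{FM}, and its combination with logarithmic asymptotics to Ignatiouk-Robert~\cite{I1,I2}.

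It remains to identify $u$. For $a\in\inte D$ this is done by a penalized maximum argument of Ekeland's type~\cite{Ek}. For $a\in\partial D$ the kernel $P_a$ has spectral radius one, and the twisted displacement of a loop has no exponential moment in the normal direction. A path to $(y,k)$ may then gain most of its displacement during one long excursion in the tree. We treat this case in three steps.
\begin{itemize}
\item[--] The equations \eqref{defH} have at most one positive solution, and it has the order of $(1+\dist(x,y))G_a(x,y)$. This gives (ii). The function $H_a$ is an analogue of the ratio limit kernels studied in~\cite{W2}.
\item[--] Because the factor $1+\dist(x,y)$ is linear and not quadratic, a loop is unlikely to make two long excursions. This is a ``one big jump'' property in the sense of~\cite{CNW}.
\item[--] By the same linear factor, if $y$ is far away then a long excursion is unlikely to begin near $o$. As in~\cite{I2}, we then split a renewal equation into a principal part and a negligible part. This gives (i).
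\end{itemize}

Section~\ref{s2} collects preliminary estimates, and Section~\ref{s3} studies the harmonic functions of $P_a$ for free $\Gamma$. The logarithmic asymptotics and the ratio limit theorem are proved, for all $\Gamma$, in Sections~\ref{s4} and~\ref{s5}. Section~\ref{s6} deals with long excursions. The two theorems are proved in Sections~\ref{s7} and~\ref{s8}.

\section{Preliminary results}\label{s2}

The letters $c,C$ denote positive constants that depend only on the chain, unless a further dependence is indicated. In particular they do not depend on $a\in D$. We write $f\asymp g$ if $cg\le f\le Cg$.

We abbreviate the function $G(x,y;\cdot)$ on $\Z^d$ to $G(x,y)$. Such functions are compared pointwise, and $*$ is their convolution. We put
\[
b=G(o,o),\qquad T_a(x)=G_a(o,x)G_a(x,o).
\]

\begin{lemma}\label{lD}
The set $D$ is compact and convex, $\inte D=\{\rho<1\}$, and $0\in\inte D$. In particular the chain is transient, and $\rho=1$ on $\partial D$.
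\end{lemma}

\begin{proof}
The function $\log\rho$ is finite and convex, hence continuous. There are paths from $(o,0)$ to each of the points $(o,\pm e_i)$, so $\rho(a)\ge ce^{c|a|}$. It remains to check that $\rho(0)<1$.

The kernel $P_0$ preserves the product of the counting measure on $\Gamma$ and the stationary law of the $I$-component. Let $Q=(\mathrm{Id}+P_0)/2$, acting on the corresponding $\ell^2$ space. The chain $Q^*Q$ is reversible, irreducible and $\Gamma$-invariant. Since $\Gamma$ is not amenable, Kesten's criterion gives $\|Q^*Q\|<1$ (see \cite[\S\S10, 12]{W}). Hence $(1+\rho(0))/2\le\|Q\|<1$.
\end{proof}

By (H1)--(H3), any two points $(x,k)$ and $(x',k')$ are joined by a path of at most $C(1+\dist(x,x')+|k-k'|)$ steps, each of probability at least $c$. This gives Harnack's inequality
\begin{equation}\label{harnack}
G(x,y;k)\le C^{\,1+\dist(x,x')+\dist(y,y')+|k-k'|}\,G(x',y';k').
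\end{equation}
Analogous inequalities hold for $G_a$ and for non-negative $P_a$-harmonic functions, uniformly in $a\in D$.

Let $F(x,y;k)$ be the probability that the chain started at $(x,0)$ makes its first visit to $\{y\}\times\Z^d$ at $(y,k)$. Put $F_a(x,y)=\sum_kF(x,y;k)e^{a\cdot k}$. Then
\begin{equation}\label{first}
G(x,y)=F(x,y)*G(y,y),\qquad G(x,y)\ge F(x,w)*G(w,y).
\end{equation}
Since $G(w,w)=b$ for $w\in\Gamma$, it follows that
\begin{equation}\label{super}
G(x,w)*G(w,y)\le b*G(x,y),\qquad w\in\Gamma,\ x,y\in V.
\end{equation}

The next lemma is a uniform version of Guivarc'h's transience theorem \cite[Theorem~7.8]{W}. The bound on spheres follows the argument of Gou\"ezel \cite[Lemma~2.5]{Go}.

\begin{lemma}\label{lunif}
We have $G_a(o,o)\le C$ for all $a\in D$. If $\Gamma$ is free, then also $\sum_{\gamma\in\Gamma,\,|\gamma|=m}T_a(\gamma)\le C$ for all $a\in D$ and $m\ge0$.
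\end{lemma}

\begin{proof}
By Fatou's lemma we may assume that $a\in\inte D$. Fix a non-abelian free subgroup of $\Gamma$ of finite rank, equal to $\Gamma$ if $\Gamma$ is free. Let $S_m$ be the set of its reduced words of length $m$. Put $\tau(\gamma)=F_a(o,\gamma)F_a(\gamma,o)$ and $s_m=\sum_{\gamma\in S_m}\tau(\gamma)$.

By \eqref{first}, $\tau(\gamma\gamma')\ge\tau(\gamma)\tau(\gamma')$. For $\gamma,\gamma'\in S_m$ there is a letter $s$ such that $\gamma s\gamma'$ is reduced. Hence $s_m^2\le Cs_{2m+1}$. On the other hand,
\[
\sum_m s_m\le\sum_{x\in V}T_a(x)=\sum_n(n+1)P_a^n(o,o)<\infty .
\]
So $\sup_ms_m$ is finite, and therefore at most $C$.

Fix $m\geq1$ with $\operatorname{Card}S_m>2C$. Some $\gamma\in S_m$ satisfies $\tau(\gamma)\le1/2$. Let $G_a'$ be the total $P_a$-weight of the loops at $o$ that avoid $\gamma$. Then $G_a(o,o)=G_a'+\tau(\gamma)G_a(o,o)$, so $G_a(o,o)\le2G'_a$. The first-return loops at $o$ have total weight less than one, and one of them passes through $\gamma$ and has weight at least $c$. Hence $G_a'\le1/c$. This proves the first bound. The second follows because $T_a(\gamma)=\tau(\gamma)G_a(o,o)^2$.
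\end{proof}

Consequently, for $a\in D$ and all $x,w,y\in V$,
\begin{equation}\label{easy}
\begin{gathered}
F_a(x,y)\asymp G_a(x,y),\qquad G_a(x,w)G_a(w,y)\le CG_a(x,y),\\
|\log G_a(x,y)|\le C(1+\dist(x,y)).
\end{gathered}
\end{equation}
Since $\log G_a(x,y)$ is convex in $a$, the last bound implies that for every compact $D'\subset\inte D$,
\begin{equation}\label{lip}
|\log G_a(x,y)-\log G_{a'}(x,y)|\le C_{D'}(1+\dist(x,y))\,|a-a'|,\qquad a,a'\in D'.
\end{equation}

We shall use Ancona's theorem \cite{An} in the following form; see \cite[\S27]{W}.

\begin{prop}\label{panc}
Let $a\in\inte D$. For every $\Delta\ge0$ there is a constant $C_{a,\Delta}$ such that $G_a(x,y)\le C_{a,\Delta}G_a(x,w)G_a(w,y)$ whenever $w$ lies within distance $\Delta$ of a geodesic from $x$ to $y$. The Martin boundary of $P_a$ is $\partial\Gamma$, and all its points are minimal.
\end{prop}

The theorem is usually stated for $t$-harmonic functions of a uniformly irreducible Markov kernel of bounded range on a hyperbolic graph, with $t$ larger than the spectral radius. To reduce to that case, conjugate $P_a$ by its Perron--Frobenius eigenfunction that depends only on the $I$-component, and divide by the eigenvalue.

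\begin{lemma}\label{lblocks}
Let $D'\subset\inte D$ be compact and let $\eps>0$. There are $\ell\ge1$ and $C'$ with the following property. Let $y\in\Gamma$, and let $o=w_0,\dots,w_m=y$ cut a geodesic into pieces of length $\ell$, the last one possibly shorter. Then
\[
\sum_{i=1}^m\log F_a(w_{i-1},w_i)\ge\log G_a(o,y)-\eps|y|-C',\qquad a\in D'.
\]
\end{lemma}

\begin{proof}
Replacing $F_a$ by $G_a$ costs at most $Cm$. By \eqref{lip}, both $\log G_a(o,y)$ and $\sum_i\log G_a(w_{i-1},w_i)$ are Lipschitz on $D'$, with a constant $O(1+|y|)$ that does not depend on $\ell$. At the cost of an error $\eps(1+|y|)/2$, we may therefore restrict $a$ to a finite subset of $D'$ that does not depend on $\ell$. On this subset, Proposition~\ref{panc} gives an error $O(1+m)=O(1+|y|/\ell)$. Now take $\ell$ large.
\end{proof}

\section{Harmonic functions}\label{s3}

In this section $\Gamma$ is free of rank $r\ge2$. We write $[x,y]$ and $[x,\xi)$ for segments and rays in its Cayley tree, replacing points of $V$ by their $\Gamma$-components. The set of ends that begin with the word $\gamma$ is denoted by $\mathcal C_\gamma$. Our main goal is Proposition~\ref{pH}.

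Let $R$ bound the distance covered in $\Gamma$ by one jump, and put $B(w)=\{z\in V:\dist(z,w)\le R\}$. Let $F^w(x,z;k)$ be the probability that the chain started at $(x,0)$ first visits $B(w)\times\Z^d$ at $(z,k)$. Put $F^w_a(x,z)=\sum_kF^w(x,z;k)e^{a\cdot k}$. If $w\in[x,y]$, every path from $x$ to $y$ meets $B(w)$. This gives the renewal equation
\begin{equation}\label{renewal}
G(x,y)=\sum_{z\in B(w)}F^w(x,z)*G(z,y),\qquad w\in[x,y].
\end{equation}
Since $F^w(x,z)\le G(x,z)$, we deduce from \eqref{harnack} and \eqref{easy} that for $w\in[x,y]$ and $a\in D$,
\begin{equation}\label{mult}
G(x,y)\le C\,G(x,w)*G(w,y),\qquad G_a(x,y)\asymp G_a(x,w)G_a(w,y).
\end{equation}

We use the following standard remark twice.

\begin{lemma}\label{lray}
Let $\mathcal L$ be a vector space of real functions. Suppose that any two non-zero non-negative elements $u,u'$ of $\mathcal L$ are positive and satisfy $\inf u/u'>0$. Then any two such elements are proportional.
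\end{lemma}

\begin{proof}
Let $s=\inf u/u'$. The function $u-su'\in\mathcal L$ is non-negative and $\inf(u-su')/u'=0$. So it vanishes.
\end{proof}

\begin{lemma}\label{ldecay}
For $a\in D$ and $x\in V$ we have $T_a(x)\le C(1+|x|)^{-1/2}$.
\end{lemma}

\begin{proof}
By Harnack's inequality we may assume that $x\in\Gamma$. Let $m=|x|$ and let $w_j$ be the prefix of $x$ of length $j$. By \eqref{mult} and Lemma~\ref{lunif}, $T_a(w_j)\ge cT_a(x)$. For $0\le j\le m$, choose letters $s,s'$ such that $w_jss'w_{m-j}$ is reduced and $s$ is not the $(j+1)$-th letter of $x$. These $m+1$ words are distinct and have length $m+2$, and $T_a\ge cT_a(x)^2$ at each of them. Lemma~\ref{lunif} gives $(m+1)T_a(x)^2\le C$.
\end{proof}

The next statement is essentially Derriennic's theorem~\cite{De}. We prove it because we need the characterization \eqref{rec}.

\begin{prop}\label{pK}
Let $a\in D$ and $\xi\in\partial\Gamma$. The limit $K_a(\cdot,\xi)$ exists. It is the only positive $P_a$-harmonic function $u$ with $u(o)=1$ such that
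\begin{equation}\label{rec}
u(x)=\sum_{z\in B(w)}F_a^w(x,z)u(z)\qquad\text{for all $x\in V$ and $w\in[x,\xi)$.}
\end{equation}
The functions $K_a(\cdot,\xi)$, $\xi\in\partial\Gamma$, are minimal and pairwise distinct.
\end{prop}

\begin{proof}
By \eqref{renewal}, every limit point of $G_a(\cdot,z)/G_a(o,z)$ as $z\to\xi$ is harmonic and satisfies \eqref{rec}. Conversely, let $u\not\equiv0$ be a non-negative harmonic solution of \eqref{rec}. It is positive by irreducibility, and for $w\in[x,\xi)$,
\[
F_a(x,w)u(w)\le u(x)\le CG_a(x,w)u(w).
\]
Choosing $w\in[x,\xi)\cap[o,\xi)$, we see that two such solutions satisfy $u(x)/u'(x)\asymp u(o)/u'(o)$. Lemma~\ref{lray} gives uniqueness, and hence the existence of the limit.

Every non-negative harmonic function satisfies \eqref{rec} with $\ge$ in place of $=$. If $h$ is harmonic and $0\le h\le K_a(\cdot,\xi)$, apply this to $h$ and to $K_a(\cdot,\xi)-h$. Both inequalities must be equalities, so $h$ is a multiple of $K_a(\cdot,\xi)$.

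Finally, if $w$ is the median of $o$, $x$ and $\xi$ in the tree, \eqref{mult} gives
\begin{equation}\label{Kest}
K_a(x,\xi)\asymp G_a(x,w)/G_a(o,w).
\end{equation}
So for $\eta\ne\xi$ and $x\in[o,\xi)$ we have $K_a(x,\eta)/K_a(x,\xi)\le C_{\xi,\eta}T_a(x)$. This tends to $0$ as $x\to\xi$, by Lemma~\ref{ldecay}.
\end{proof}

By Martin's theorem, each non-negative $P_a$-harmonic function is an integral of the $K_a(\cdot,\xi)$ with respect to a unique measure on $\partial\Gamma$. The same proof applies to the transposed kernel. Thus $\check K_a$ exists, it represents uniquely the non-negative solutions of $uP_a=u$, and
\begin{equation}\label{Kcheck}
\check K_a(y,\xi)\asymp G_a(w,y)/G_a(w,o),
\end{equation}
where $w$ is the median of $o$, $y$ and $\xi$. Both kernels are continuous in $\xi$.

For random walks on $\F_r$, the next lemma also follows from the work of Lalley~\cite{La}.

\begin{lemma}\label{ldiv}
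If $a\in\partial D$, then $\sum_{\gamma\in\Gamma}T_a(\gamma)=\infty$.
\end{lemma}

\begin{proof}
Suppose that the sum is finite. The numbers $s_m=\sum_{|\gamma|=m}T_a(\gamma)$ tend to $0$, and $s_{m+l}\le Cs_ms_l$ by \eqref{mult}. So $s_m=O(e^{-2\delta m})$ for some $\delta>0$. Put
\[
f(z)=G_a(z,o)e^{\delta|z|},\qquad h(x)=\sum_{z\in V}G_a(x,z)f(z).
\]
If $w$ is the median of $o$, $x$ and $z$, then $|z|=|w|+|w^{-1}z|$, and \eqref{mult} gives $G_a(x,z)G_a(z,o)\asymp G_a(x,o)T_a(w^{-1}z)$. Hence
\[
h(x)\le CG_a(x,o)\sum_{w\in[o,x]}e^{\delta|w|}\sum_ms_me^{\delta m}\le C'f(x).
\]
It follows that $P_ah=h-f\le(1-1/C')h$, so that $\rho(a)<1$. This contradicts Lemma~\ref{lD}.
\end{proof}

\begin{prop}\label{pH}
For $a\in\partial D$, the equations \eqref{defH} have at most one non-negative solution $H_a$. It satisfies
\begin{equation}\label{Hest}
H_a(x,y)\asymp(1+\dist(x,y))\,G_a(x,y).
\end{equation}
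Moreover, there is a probability measure $\lambda_a$ with full support in $\partial\Gamma$ such that
\begin{equation}\label{Hrep}
H_a(x,y)=\int K_a(x,\xi)\check K_a(y,\xi)\,d\lambda_a(\xi).
\end{equation}
\end{prop}

\begin{proof}
Let $H$ be a non-negative solution, and let $\nu_y$ be the measure that represents $H(\cdot,y)$. By uniqueness of the representation, $\nu_y=\sum_z\nu_zP_a(z,y)$. So for every clopen set $A\subset\partial\Gamma$, the function $y\mapsto\nu_y(A)$ is represented through $\check K_a$ by a unique measure $\Pi(A\times\cdot)$. This set function is additive on clopen rectangles, and by compactness it extends to a probability measure on $\partial\Gamma\times\partial\Gamma$. Thus
\[
H(x,y)=\int K_a(x,\xi)\check K_a(y,\eta)\,d\Pi(\xi,\eta),
\]
and $\Pi$ is determined by $H$.

We have $K_a(\gamma^{-1}x,\xi)=K_a(x,\gamma\xi)K_a(\gamma^{-1},\xi)$, and similarly for $\check K_a$. The invariance of $H$ therefore yields, for Borel sets $A\subset\partial\Gamma\times\partial\Gamma$,
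\[
\Pi(\gamma A)=\int_AK_a(\gamma^{-1},\xi)\check K_a(\gamma^{-1},\eta)\,d\Pi(\xi,\eta).
\]
Let $s_1,s_2$ be letters such that $\gamma s_1$ and $\gamma s_2$ are reduced. By \eqref{Kest} and \eqref{Kcheck}, the integrand has the order of $T_a(\gamma)$ on $\mathcal C_{s_1}\times\mathcal C_{s_2}$. Hence
\begin{equation}\label{shadow}
\Pi(\mathcal C_{\gamma s_1}\times\mathcal C_{\gamma s_2})\asymp T_a(\gamma)\,\Pi(\mathcal C_{s_1}\times\mathcal C_{s_2}).
\end{equation}

Fix $s_1\ne s_2$. The sets on the left of \eqref{shadow} are then pairwise disjoint. Every word becomes an admissible $\gamma$ when a suitable letter is appended, so by Lemma~\ref{ldiv} the sum of $T_a(\gamma)$ over the admissible $\gamma$ is infinite. It follows that all these sets have measure zero. As $s_1\neq s_2$ vary, they cover the complement of the diagonal. So $\Pi$ is a measure $\lambda_a$ on the diagonal, which proves \eqref{Hrep}.

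We now argue as in Sullivan's shadow lemma~\cite{Su}. For any letters $s,s'$ there is a letter $s''$ such that $ss''s'$ is reduced. Then \eqref{shadow} gives $\lambda_a(\mathcal C_s)\ge\lambda_a(\mathcal C_{ss''s'})\ge c\lambda_a(\mathcal C_{s'})$. So $\lambda_a(\mathcal C_s)\asymp1$ for all letters $s$, and by \eqref{shadow} again,
\[
\lambda_a(\mathcal C_\gamma)\asymp T_a(\gamma),\qquad\gamma\in\Gamma.
\]
In particular $\lambda_a$ has full support.

Let $y\in\Gamma$ and $w\in[o,y]$. The set of ends $\xi$ such that $w$ is the median of $o$, $y$ and $\xi$ is contained in $\mathcal C_w$, and it contains a cylinder $\mathcal C_{ws}$ with $ws$ reduced. Its measure therefore has the order of $T_a(w)$. By \eqref{Kcheck} and \eqref{mult},
\[
H(o,y)\asymp\sum_{w\in[o,y]}T_a(w)\frac{G_a(w,y)}{G_a(w,o)}=\sum_{w\in[o,y]}G_a(o,w)G_a(w,y)\asymp(1+|y|)G_a(o,y).
\]
Invariance and Harnack's inequality give \eqref{Hest} for all $x,y\in V$. Uniqueness follows from Lemma~\ref{lray}, applied to the space of invariant functions with $P_aH=H=HP_a$.
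\end{proof}

\section{Large deviation estimates}\label{s4}

In this section and the next, $\Gamma$ is any non-elementary hyperbolic group. We compute the logarithmic asymptotics of the Green function, beginning with the $\Z^d$-directions. Let $\sigma(k)=\max_{a\in D}a\cdot k$. Then $\sigma(k)\asymp|k|$, and Lemma~\ref{lunif} gives
\begin{equation}\label{bup}
b(k)\le Ce^{-\sigma(k)}.
\end{equation}

\begin{lemma}\label{lb}
As $|k|\to\infty$, $\log b(k)=-\sigma(k)+o(|k|)$.
\end{lemma}

\begin{proof}
Stopping the chain at its first visit to $(o,k)$ gives $b(k+l)\ge b(k)b(l)/b(0)$. So $\psi(k)=-\log(b(k)/b(0))$ is subadditive, and it is Lipschitz by \eqref{harnack}. Hence there is a convex, positively homogeneous function $\sigma'$ on $\R^d$ with $\psi\ge\sigma'$ and $\psi(k)=\sigma'(k)+o(|k|)$. It is the support function of a compact convex set $D'$, and $D\subset D'$ by \eqref{bup}. If $a\in\inte D'$, then $\sum_kb(k)e^{a\cdot k}<\infty$, so $a\in D$. Thus $D'=D$.
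\end{proof}

\begin{prop}\label{pLD}
As $N=|y|+|k|\to\infty$, $\log G(o,y;k)=\Lambda(y,k)+o(N)$.
\end{prop}

\begin{proof}
The upper bound holds because $G(o,y;k)e^{a\cdot k}\le G_a(o,y)$ for every $a$. For the lower bound we may assume that $y\in\Gamma$. Fix $0<\delta<1/2$ and apply Lemma~\ref{lblocks} with $D'=(1-\delta)D$ and $\eps=\delta$. Put
\[
\mu=F(w_0,w_1)*\dots*F(w_{m-1},w_m),\qquad f(a)=\sum_{i=1}^m\log F_a(w_{i-1},w_i).
\]
By \eqref{first}, $G(o,y)\ge\mu*b$. The function $f$ is convex, and smooth on $\inte D$. By \eqref{easy}, $|f|\le C|y|$ on $D$, where $C$ does not depend on $\delta$.

Let $a^*$ minimize $f(a)-a\cdot k$ on $D'$, and put $g=k-\nabla f(a^*)$. The first-order condition says that $a\cdot g\le a^*\cdot g$ for all $a\in D'$, that is, $(1-\delta)\sigma(g)=a^*\cdot g$. By convexity of $f$,
\[
a^*\cdot g\le a^*\cdot k+f(0)-f(a^*)\le CN.
\]
Therefore
\begin{equation}\label{g}
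|g|\le CN,\qquad\sigma(g)\le a^*\cdot g+C\delta N.
\end{equation}

The probability measure $\mu(l)e^{a^*\cdot l-f(a^*)}$ on $\Z^d$ has mean $\nabla f(a^*)$. It is the law of a sum of $m$ independent vectors. Their variances are at most $C_\delta$, since $D'$ is compact in $\inte D$ and there are finitely many pieces up to translation. By Chebyshev's inequality, there is $l\in\Z^d$ such that
\[
|l-\nabla f(a^*)|\le C_\delta\sqrt{m+1},\qquad\mu(l)\ge c_\delta(m+1)^{-d/2}e^{f(a^*)-a^*\cdot l}.
\]
Using $G(o,y;k)\ge\mu(l)b(k-l)$, Lemma~\ref{lb} and \eqref{g}, we obtain for fixed $\delta$
\begin{align*}
\log G(o,y;k)&\ge f(a^*)-a^*\cdot\nabla f(a^*)-\sigma(g)-o(N)\\
&\ge f(a^*)-a^*\cdot k-C\delta N-o(N).
\end{align*}
By Lemma~\ref{lblocks}, the last expression is at least $\Lambda(y,k)-C\delta N-o(N)$. Let $\delta\to0$.
\end{proof}

\section{Ratio limit theorem}\label{s5}

Let $(y_n,k_n)\in E$ be such that $N_n=|y_n|+|k_n|\to\infty$. We say that a sequence $a_n\in D$ is \emph{adapted} to $(y_n,k_n)$ if it nearly minimizes \eqref{saddle}, that is, if
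\[
\log G_{a_n}(o,y_n)-a_n\cdot k_n=\Lambda(y_n,k_n)+o(N_n).
\]
The sequence $a(y_n,k_n)$ is always adapted. The proof below follows the method of \cite{FM,I1}.

\begin{prop}\label{pratio}
If $(a_n)$ is adapted to $(y_n,k_n)$ and $a_n\to a$, then
\[
\lim_{n\to\infty}\frac{G(x,y_n;k_n-v)}{G(x,y_n;k_n)}=e^{a\cdot v},\qquad x\in V,\ v\in\Z^d.
\]
\end{prop}

\begin{proof}
We regard $p$ and $G$ as kernels on $E$, and put $\bar p=(\mathrm{Id}+p)/2$. Choose $m$ so that $Q=\bar p^{\,m}$ gives positive probability to all the jumps from $(x,0)$ to $(x,v)$ with $x\in V$ and $|v|\le1$. Then $G=Q_0\sum_{i\geq0}Q^i$, where $Q_0=\frac12\sum_{i<m}\bar p^{\,i}$.

Let $\beta$ be the uniform law on $\{v\in\Z^d:|v|\le1\}$, acting on the $\Z^d$-coordinate. Choose $\theta>0$ so small that $Q'=Q-\theta\beta$ is non-negative and $\theta\sum_v\beta(v)e^{a'\cdot v}\le1/2$ for all $a'$ in a neighbourhood of $D$. Put $\kappa=\sum_{i\ge0}\theta^i\beta^{*i}$. Since $\beta$ commutes with $Q'$,
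\[
G(x,y)=\sum_{j\ge1}A_j(x,y)*\kappa^{*j},\qquad A_j=Q_0(Q')^{j-1}.
\]
Here $A_j(x,y;u)=0$ unless $\dist(x,y)+|u|\le Cj$.

Let $S$ be a random vector with law $\P(S=k)=G(x,y_n;k)e^{a_n\cdot k}/G_{a_n}(x,y_n)$. By the last display we can write
\[
S=U+X_1+\dots+X_J,\qquad\dist(x,y_n)+|U|\le CJ.
\]
The $X_i$ are i.i.d.\ and independent of $(U,J)$, with law proportional to $\kappa(v)e^{a_n\cdot v}$. Uniformly in $n$, they have an exponential moment, and they take each value $v$ with $|v|\le1$ with probability at least $c$.

Let $k=k_n+v$ with $v$ fixed. By Proposition~\ref{pLD} and Harnack's inequality,
\begin{equation}\label{subexp}
\P(S=k)=e^{-o(N_n)}.
\end{equation}
Let $c_1>0$ be small and $n$ large. If $J\le c_1N_n$, then $|y_n|$ and $|U|$ are at most $N_n/8$, so that $S=k$ forces $|X_1|+\dots+|X_J|\ge N_n/2$. By the exponential Chebyshev inequality,
\[
\P(S=k,\ J\le c_1N_n)\le e^{-cN_n}.
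\]

Fix a basis vector $e_i$. For some $\alpha>0$ independent of $n$, each $X_j$ can be generated as follows. With probability $\alpha$ it is a fair choice between $0$ and $e_i$, and otherwise it is drawn from a residual law. Let $M$ be the number of fair choices among $X_1,\dots,X_J$, and let $M'$ be the number of those equal to $e_i$. Given $M$, the variable $M'$ is binomial with parameters $M$ and $1/2$, and it is independent of $S-M'e_i$.

For small $\eta>0$ consider the event
\[
\mathcal A=\{M\ge\alpha c_1N_n/2,\ |M'-M/2|\le\eta M\}.
\]
The previous estimate and the binomial tail bounds give $\P(S=k,\ \mathcal A^c)\le e^{-c_\eta N_n}$ for large $n$. On $\mathcal A$, changing $M'$ by one changes its binomial weight by a factor $1+O(\eta)$. Summing over the values of $(M,M')$, we get for large $n$
\[
\P(S=k\pm e_i)\ge(1-C\eta)\bigl(\P(S=k)-e^{-c_\eta N_n}\bigr).
\]
In view of \eqref{subexp}, and since $\eta$, $i$ and $v$ are arbitrary, $\P(S=k_n-v)/\P(S=k_n)\to1$ for every $v$. This is the assertion.
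\end{proof}

\begin{cor}\label{cratio}
\begin{enumerate}
\item[1)] If $(a_n)$ is adapted to $(y_n,k_n)$ and $a_n\to a$, then every limit point of $K(\cdot,(y_n,k_n))$ has the form $e^{a\cdot v}u(x)$, where $u>0$ and $P_au=u$.
\item[2)] If $(a_n)$ and $(a_n')$ are adapted to the same sequence, then $a_n-a_n'\to0$.
\item[3)] For $q\in\R^d\setminus\{0\}$ there is a unique point $a(q)\in D$ with $a(q)\cdot q=\sigma(q)$. The map $q\mapsto a(q)$ is continuous and maps onto $\partial D$. For fixed $y$, $a(y,k)-a(k)\to0$ as $|k|\to\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Limit points of the Martin kernel are positive by \eqref{harnack} and harmonic by (H2). So 1) follows from Proposition~\ref{pratio}. So does 2), after passing to subsequences.

For fixed $y$, \eqref{easy} gives $\Lambda(y,k)=-\sigma(k)+O(1)$. If $a$ and $a'$ both maximize $a\cdot q$ on $D$, then both constant sequences are adapted to $(o,\lfloor nq\rfloor)$, so $a=a'$ by 2). Thus $D$ is strictly convex, and $a(\cdot)$ is continuous and onto $\partial D$. Finally, $a(k_n)$ is adapted to $(y,k_n)$ whenever $|k_n|\to\infty$, and 2) gives the last claim.
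\end{proof}

\begin{cor}\label{cvert}
Suppose that $\Gamma$ is free. Then $H_a$ exists for every $a\in\partial D$. If $|k_n|\to\infty$ and $a(k_n)\to a$, then
\[
\lim_{n\to\infty}\frac{G(x,y;k_n-v)}{b(k_n)}=e^{a\cdot v}H_a(x,y),\qquad x,y\in V,\ v\in\Z^d.
\]
\end{cor}

\begin{proof}
By Harnack's inequality and Proposition~\ref{pratio}, every subsequence has a further subsequence along which these ratios converge to $e^{a\cdot v}H(x,y)$, for some positive function $H$. This function is $\Gamma$-invariant and $H(o,o)=1$. Passing to the limit in $G=\mathrm{Id}+pG=\mathrm{Id}+Gp$ gives $P_aH=H=HP_a$. So $H$ solves \eqref{defH}, and by Proposition~\ref{pH} it does not depend on the subsequence. By Corollary~\ref{cratio}, every $a\in\partial D$ is the limit of some sequence $a(k_n)$ with $|k_n|\to\infty$.
\end{proof}

\section{Principal part of the renewal equation}\label{s6}

In this section $\Gamma$ is free. We show that when $y$ is far away, the sum in \eqref{renewal} is carried by bounded values of the first displacement, uniformly in the total displacement. For $L\geq0$ let $b^L(v)=b(v)$ if $|v|>L$, and $b^L(v)=0$ otherwise.

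\begin{lemma}\label{lalign}
Let $|k_n|\to\infty$, $a(k_n)\to a$ and $\eta>0$. Call a vector $v\ne0$ aligned if $|a(v)-a|<\eta$. Then
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1{b(k_n)}\sum_{|v|>L,\ v\text{ not aligned}}b(v)\,b(k_n-v)=0.
\]
\end{lemma}

\begin{proof}
By compactness of the unit sphere, there is $\delta>0$ such that $\sigma(v)\ge a\cdot v+2\delta|v|$ for all non-aligned $v$. In view of \eqref{bup}, it suffices to show that for large $n$,
\begin{equation}\label{potter}
b(k_n-v)\le Cb(k_n)e^{a\cdot v+\delta|v|},\qquad v\in\Z^d.
\end{equation}

Let $u=\pm e_i$. By Corollary~\ref{cvert}, $\log(b(k-u)/b(k))-a(k)\cdot u\to0$ as $|k|\to\infty$. The map $a(\cdot)$ is uniformly continuous on the unit sphere. So there is $0<t<1/2$ such that, for large $n$,
\[
\log\bigl(b(k-u)/b(k)\bigr)\le a\cdot u+\delta\qquad\text{whenever }|k-k_n|\le t|k_n|.
\]
Summing along a shortest lattice path proves \eqref{potter} for $|v|\le t|k_n|$.

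For $|v|>t|k_n|$ we use $b(k_n-v)\le Ce^{-a\cdot(k_n-v)}$, together with the bound $b(k_n)\ge e^{-a\cdot k_n-\delta t|k_n|}$. The latter holds for large $n$ by Lemma~\ref{lb}.
\end{proof}

\begin{prop}\label{pjump}
As $L\to\infty$,
\[
\eps(L):=\sup_{k\in\Z^d}\frac{(b^L*b^L)(k)}{b(k)}\longrightarrow0.
\]
\end{prop}

\begin{proof}
The function $b$ is summable, so $(b^L*b^L)(k)\to0$ for each fixed $k$. Since $\eps(L)$ is non-increasing, it suffices by compactness to prove that
\begin{equation}\label{goal}
\lim_{L\to\infty}\limsup_{n\to\infty}\frac{(b^L*b^L)(k_n)}{b(k_n)}=0
\end{equation}
whenever $|k_n|\to\infty$ and $a(k_n)\to a$.

Fix $j\geq1$ and $x,y\in\Gamma$ with $|x|=|y|=j$ and $o\in[x,y]$. By Corollary~\ref{cvert} there are $\eta>0$ and $L_0$ such that
\begin{equation}\label{comp}
\tfrac12H_a(z,z')b(v)\le G(z,z';v)\le2H_a(z,z')b(v)
\end{equation}
for all $z,z'\in\{x,o,y\}$ and all aligned $v$ with $|v|>L_0$. For $L\ge L_0$ write
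\[
(b^L*b^L)(k_n)=\bigl(S_n(L)+r_n(L)\bigr)b(k_n),
\]
where $S_n(L)$ collects the terms in which both $v$ and $k_n-v$ are aligned. By Lemma~\ref{lalign}, $\lim_L\limsup_nr_n(L)=0$.

We evaluate at $k_n$ the inequality $G(x,o)*G(o,y)\le b*G(x,y)$ given by \eqref{super}, and divide by $b(k_n)$. By \eqref{comp}, \eqref{Hest} and \eqref{mult}, the left side is at least
\[
\tfrac14H_a(x,o)H_a(o,y)S_n(L)\ge cj^2G_a(x,y)S_n(L).
\]
The right side is $\sum_vG(x,y;v)b(k_n-v)/b(k_n)$. We split it into four parts, and let $n\to\infty$ with $L$ fixed.
\begin{itemize}
\item[--] By Corollary~\ref{cvert}, the terms with $|v|\le L$ contribute at most $G_a(x,y)+o(1)$.
\item[--] For the same reason, the terms with $|k_n-v|\le L$ contribute at most $G_a(o,o)H_a(x,y)+o(1)$.
\item[--] By \eqref{comp}, the remaining terms with both vectors aligned contribute at most $2H_a(x,y)S_n(L)$.
\item[--] By Harnack's inequality, all the other terms contribute at most $C_jr_n(L)$.
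\end{itemize}
Since $H_a(x,y)\le CjG_a(x,y)$, dividing by $G_a(x,y)$ gives
\[
(cj^2-Cj)S_n(L)\le Cj+C_j'\,r_n(L)+o(1).
\]
Here $c$ and $C$ do not depend on $j$, and $S_n(L)$ is finite. So for large $j$, the left side of \eqref{goal} is at most $C/j$. Let $j\to\infty$.
\end{proof}

Choose $L$ with $\eps(L)\le1$. By Harnack's inequality, $b*b\le b^L*b^L+2(b-b^L)*b\le Cb$. Since $G(x,y)=F(x,y)*G(y,y)$ and $G(y,y)\asymp b$, we get $b*G(x,y)\le CG(x,y)$. Together with \eqref{super} and \eqref{mult}, this gives
\begin{equation}\label{convanc}
G(x,y)\asymp G(x,w)*G(w,y),\qquad w\in[x,y].
\end{equation}

\begin{prop}\label{ptail}
For every $\eps>0$ there are $j$ and $L$ such that
\[
b^L*G(o,y)\le\eps\,G(o,y)\qquad\text{for all $y\in V$ with $|y|\ge j$.}
\]
\end{prop}

\begin{proof}
Let $w\in\Gamma$ with $|w|=j\ge1$. We claim that
\begin{equation}\label{claim}
\lim_{L\to\infty}\ \sup_k\frac{(b^L*G(o,w))(k)}{G(o,w;k)}\le\frac Cj.
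\end{equation}
Consider sequences $L_n\to\infty$ and $k_n$. If $k_n$ is bounded, the ratio tends to $0$. So we may assume that $|k_n|\to\infty$ and $a(k_n)\to a$. For fixed $M$ and $L_n\ge M$, Harnack's inequality gives
\[
(b^{L_n}*G(o,w))(k_n)\le\sum_{|u|\le M}G(o,w;u)b(k_n-u)+C_j\eps(M)b(k_n).
\]
By Corollary~\ref{cvert}, the sum on the right is at most $(G_a(o,w)+o(1))b(k_n)$. By the same corollary and \eqref{Hest},
\[
G(o,w;k_n)\sim H_a(o,w)b(k_n)\ge cjG_a(o,w)b(k_n).
\]
Letting $n\to\infty$ and then $M\to\infty$ proves \eqref{claim}.

There are finitely many $w$ with $|w|=j$. So for some $L$ we have $b^L*G(o,w)\le(2C/j)G(o,w)$ for all of them. If $|y|\ge j$, let $w$ be the point of $[o,y]$ with $|w|=j$. Using \eqref{convanc} twice,
\[
b^L*G(o,y)\le C\,b^L*G(o,w)*G(w,y)\le\frac{C'}j\,G(o,w)*G(w,y)\le\frac{C''}j\,G(o,y).
\]
The constant $C''$ does not depend on $j$, and the proposition follows.
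\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{s7}

We treat the two kinds of sequences in turn, and then describe the boundary.

\medskip\noindent
{\bf Case 1: $y_n\to\xi$.} By Corollary~\ref{cratio}, any limit point of the Martin kernels has the form $e^{a\cdot v}u(x)$, with $u>0$, $P_au=u$ and $u(o)=1$. We pass to a subsequence along which the kernels converge, and check that $u$ satisfies \eqref{rec}.

Let $w\in[x,\xi)$. For large $n$ we have $w\in[x,y_n]$, and \eqref{renewal} reads
\[
\frac{G(x,y_n;k_n)}{G(o,y_n;k_n)}=\sum_{z\in B(w)}\sum_{v\in\Z^d}F^w(x,z;v)\,\frac{G(z,y_n;k_n-v)}{G(o,y_n;k_n)}.
\]
The principal part, formed by the terms with $|v|\le L$, converges to
\[
\sum_{z\in B(w)}\sum_{|v|\le L}F^w(x,z;v)e^{a\cdot v}u(z).
\]
By Harnack's inequality, the other terms add up to at most
\[
C_{x,w}\,\frac{(b^L*G(o,y_n))(k_n)}{G(o,y_n;k_n)}.
\]
By Proposition~\ref{ptail}, the upper limit of this quantity as $n\to\infty$ tends to $0$ as $L\to\infty$. So $u$ satisfies \eqref{rec}, and $u=K_a(\cdot,\xi)$ by Proposition~\ref{pK}. This proves (i).

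\medskip\noindent
{\bf Case 2: $y_n=y$.} Here $|k_n|\to\infty$. By Corollary~\ref{cratio}, $a(k_n)\to a$ and $a\in\partial D$. Assertion (ii) now follows from Corollary~\ref{cvert}.

\medskip\noindent
{\bf The boundary.} Consider the limits in $(V\cup\partial\Gamma)\times D$ of the sequences $(y_n,a(y_n,k_n))$ with $N_n\to\infty$. They form a closed set, which is contained in $\mathcal M$ and contains $V\times\partial D$ by Corollary~\ref{cratio}.

This set also contains $\partial\Gamma\times\inte D$. Indeed, given $a\in\inte D$ and $y_n\to\xi$, let $k_n$ be a lattice point nearest to $\nabla_a\log G_a(o,y_n)$. By convexity, $a$ minimizes \eqref{saddle} for $(y_n,k_n)$ up to a bounded error. So the constant sequence $a$ is adapted, and $a(y_n,k_n)\to a$ by Corollary~\ref{cratio}.

The set of limits is therefore $\mathcal M$. By (i), (ii) and compactness, the Martin boundary consists exactly of the functions $h_{\zeta,a}$ with $(\zeta,a)\in\mathcal M$. A diagonal argument, using (i) and (ii) again, shows that $h_{\zeta,a}$ depends continuously on $(\zeta,a)$.

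The point $a$ is determined by $h_{\zeta,a}(o,v)=e^{a\cdot v}$. So the functions $h_{\xi,a}$ are pairwise distinct, by Proposition~\ref{pK}. To see that they are minimal, let $h$ be harmonic with $0\le h\le h_{\xi,a}$. It is a mixture of boundary functions $e^{a'\cdot v}u(x)$ with $u(o)=1$. We have $h(o,v)\le e^{a\cdot v}$ for all $v\in\Z^d$, so the mixing measure is carried by $\{a'=a\}$. Thus $h(x,v)=e^{a\cdot v}u(x)$, with $P_au=u$ and $0\le u\le K_a(\cdot,\xi)$. By Proposition~\ref{pK}, $h$ is a multiple of $h_{\xi,a}$.

By \eqref{Hrep}, $h_{y,a}$ is the mixture of the functions $h_{\xi,a}$ with respect to the measure
\[
\check K_a(y,\xi)\,d\lambda_a(\xi)/H_a(o,y).
\]
This measure has full support, so $h_{y,a}$ is not minimal. By uniqueness of the representation and continuity of $\check K_a$, we have $h_{y,a}=h_{y',a}$ if and only if $\check K_a(y,\cdot)/\check K_a(y',\cdot)$ is constant.

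Finally, this ratio equals $\lim_{z\to\xi}G_a(z,y)/G_a(z,y')$. By \eqref{mult}, it has the order of $1/G_a(y,y')$ when $y\in[y',\xi)$, and the order of $G_a(y',y)$ when $y'\in[y,\xi)$. If it is constant, then $G_a(y,y')G_a(y',y)\ge c$, and Lemma~\ref{ldecay} bounds $\dist(y,y')$. This proves (iii). \qed

\section{Proof of Theorem~\ref{th2}}\label{s8}

Now $\Gamma$ is any non-elementary hyperbolic group, and $a\in\inte D$ is fixed. Constants may depend on $a$. Since $\rho(a)<1$, there is $\delta>0$ such that
\begin{equation}\label{expdec}
\sum_{|x|=m}T_a(x)\le\sum_{n\ge cm}(n+1)P_a^n(o,o)\le Ce^{-2\delta m}.
\end{equation}

\begin{lemma}\label{lliou}
Let $\xi\in\partial\Gamma$, and let $u$ be a positive $P_a$-harmonic function such that $u(x)\le C'e^{\delta|x|}K_a(x,\xi)$ for some $C'$ and all $x\in V$. Then $u$ is a multiple of $K_a(\cdot,\xi)$.
\end{lemma}

\begin{proof}
Let $\nu$ be the measure on $\partial\Gamma$ that represents $u$, and let $A\subset\partial\Gamma\setminus\{\xi\}$ be compact. For $\gamma\in\Gamma$, let $A_\gamma$ be the closed set of those $\eta\in A$ that are reached by a geodesic ray from $o$ through $\gamma$.

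By Proposition~\ref{panc}, $K_a(\gamma,\eta)\ge c/G_a(o,\gamma)$ for $\eta\in A_\gamma$. Hence $\nu(A_\gamma)\le CG_a(o,\gamma)u(\gamma)$. If $A_\gamma\ne\emptyset$, the Gromov product of $\gamma$ and $\xi$ at $o$ is bounded in terms of $A$. The same proposition then gives $K_a(\gamma,\xi)\le C_AG_a(\gamma,o)$. So for every $m$,
\[
\nu(A)\le\sum_{|\gamma|=m}\nu(A_\gamma)\le C_A'\,e^{\delta m}\sum_{|\gamma|=m}T_a(\gamma).
\]
By \eqref{expdec}, $\nu(A)=0$.
\end{proof}

Let $y_n\to\xi$ and $a(y_n,k_n)\to a$. By \eqref{lip}, the constant sequence $a$ is adapted to $(y_n,k_n)$. For large $n$ the point $a(y_n,k_n)$ is interior, so $k_n$ is the gradient of $\log G_{a'}(o,y_n)$ at $a'=a(y_n,k_n)$. By \eqref{lip} again, $N_n\asymp|y_n|$. Put
\[
W_n(x)=\frac{G(x,y_n;k_n)e^{a\cdot k_n}}{G_a(x,y_n)},\qquad x\in V.
\]
Then $0<W_n\le1$, and $W_n(o)=e^{-o(N_n)}$ by Proposition~\ref{pLD}. Let $x_n$ be a point where $W_n(x)e^{-\delta|x|}$ is maximal. Comparison with $x=o$ shows that $|x_n|=o(N_n)$.

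We claim that $(x_n)$ is bounded. Otherwise, pass to a subsequence along which $|x_n|\to\infty$, and write $x_n=\gamma_n\tilde x$ with $\gamma_n\in\Gamma$ and $|\tilde x|=0$. Put $y_n'=\gamma_n^{-1}y_n$, so that $|y_n'|=|y_n|+o(N_n)\to\infty$. Along a further subsequence we may assume three things: $\tilde x$ is constant, $y_n'\to\xi'\in\partial\Gamma$, and $|\gamma_ns|=|\gamma_n|-1$ for a fixed generator $s$.

By Harnack's inequality, $\log G_{a'}(o,y_n')=\log G_{a'}(o,y_n)+o(N_n)$ uniformly in $a'\in D$. So $a$ is also adapted to $(y_n',k_n)$. By Corollary~\ref{cratio}, we may assume that $G(x,y_n';k_n)/G(\tilde x,y_n';k_n)$ converges to a positive $P_a$-harmonic function $u(x)$. Then
\[
\lim_{n\to\infty}\frac{W_n(\gamma_nx)}{W_n(x_n)}=\frac{u(x)K_a(\tilde x,\xi')}{K_a(x,\xi')},\qquad x\in V.
\]
By the choice of $x_n$, the ratio on the left is at most $e^{\delta(|\gamma_nx|-|\gamma_n|)}\le e^{\delta|x|}$. Lemma~\ref{lliou} shows that the right side is constant, and its value at $\tilde x$ is $1$. But for $x=s$ the ratio on the left is at most $e^{-\delta}$. This contradiction proves the claim.

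Since $(x_n)$ is bounded, Harnack's inequality gives $W_n(x)\le e^{\delta|x|}W_n(x_n)\le C'e^{\delta|x|}W_n(o)$. Hence every limit point $e^{a\cdot v}u(x)$ of $K(\cdot,(y_n,k_n))$ satisfies $u(x)\le C'e^{\delta|x|}K_a(x,\xi)$. By Lemma~\ref{lliou}, $u=K_a(\cdot,\xi)$, which proves the convergence.

That every pair $(\xi,a)\in\partial\Gamma\times\inte D$ occurs, and that $h_{\xi,a}$ is minimal, is proved exactly as in Section~\ref{s7}. Those two arguments use only Corollary~\ref{cratio} and the minimality of $K_a(\cdot,\xi)$, which here comes from Proposition~\ref{panc}. \qed

\end{document}
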